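\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage,url}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\OO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fQ}{\mathfrak Q}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\N}{N}

\begin{document}

\title{Six Parameters for $\SL_2(\Z)$ and Skolem's Problem over
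Rings of $S$-Integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Skolem asked whether the integer solutions of $x_1x_2-x_3x_4=1$ are the
values of a single quadruple of polynomials. Vaserstein showed that they
are, using $46$ parameters. We give an explicit parametrization with $6$
parameters, of degree $9$. Over $\Z$ the proof uses only a Pell equation,
Dirichlet's theorem, and quadratic reciprocity.

The same polynomial matrix parametrizes $\SL_2(\OO)$ for every ring $\OO$
of $S$-integers in a global field, except possibly the rings of integers of
totally imaginary number fields. With a seventh parameter there is no
exception. This answers the question of Larsen and Nguyen whether the number
of parameters can be bounded independently of the number field. In view of
Zannier's lower bound, the least number of parameters lies between $4$ and
$7$ for the ring of integers of every number field.
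\end{abstract}

\maketitle

\section{Introduction}

A subset of $\Z^m$ is a {\em polynomial family} with $d$ {\em parameters}
if it is the image of $\Z^d$ under a polynomial map with integer
coefficients. A classical example is the set of solutions of
$x_1x_2=x_3x_4$, which consists of the quadruples $(ab,cd,ac,bd)$.
In 1938 Skolem \cite[p.~23]{skolem} asked whether the solutions of
$x_1x_2-x_3x_4=1$, that is, the elements of $\SL_2(\Z)$, also form a
polynomial family. He expected that they do not. Continued fractions write
every such matrix as a product of elementary matrices, but the number of
factors is unbounded. Nevertheless Vaserstein \cite{vaserstein} proved that
$\SL_2(\Z)$ is a polynomial family. His parametrization has $46$
parameters and degree at most $78$.

In this paper we study how many parameters are needed. For a commutative
ring $\OO$, let $\nu(\OO)$ be the least $d$ for which some matrix in
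$\SL_2(\Z[X_1,\ldots,X_d])$ maps $\OO^d$ onto $\SL_2(\OO)$. Thus
$\nu(\Z)\le 46$, and we know of no later improvement. Zannier
\cite{zannier96} proved that $\nu(\OO)\ge4$ when $\OO$ is the ring of
integers of a number field. Larsen and Nguyen \cite{ln} proved that
$\nu(\OO)$ is finite for imaginary quadratic fields, and they raised the
following questions \cite[Remark~10]{ln}.

\begin{problem}\label{problem}
Let $\OO$ run over the rings of integers of all number fields.
\begin{enumerate}[(a)]
\item Is $\nu(\OO)$ bounded?
\item What is its value?
\end{enumerate}
\end{problem}

We answer (a) and confine (b) to four possibilities. Put
$n=x^2+txy+y^2$ and $s=t-n$. We prove in Theorem~\ref{main} that every
element of $\SL_2(\Z)$ is equal to
\begin{equation}\label{formula}
\begin{bmatrix}1&0\\u_1&1\end{bmatrix}
\begin{bmatrix}x+yn&1-ns\\-1-y^2s&s(x+ys)\end{bmatrix}
\begin{bmatrix}1&0\\u_2&1\end{bmatrix}
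\begin{bmatrix}1&u_3\\0&1\end{bmatrix}
\end{equation}
for some integers $u_1,u_2,u_3,x,y,t$. Hence $\nu(\Z)\le6$. The same
formula works over the $S$-integers of any global field as soon as $S$
contains a place that is not complex. After one more elementary factor is
appended it works over all rings of $S$-integers, so that
$\nu(\OO)\le7$. We do not determine the exact value of $\nu(\OO)$; in
particular, $\nu(\Z)$ is one of $4$, $5$, $6$, and we do not know which.

When $\OO$ is a ring of $S$-integers in a number field and has infinitely
many units, elementary matrices alone give a parametrization. Cooke and
Weinberger \cite{cw} showed this under the Generalized Riemann Hypothesis,
with five factors if there is a real place. Unconditionally, five factors
suffice for suitable localizations of $\Z$ by Zannier \cite{zannier03} and
for $\Z[1/p]$ by Vsemirnov \cite{vsemirnov}. Nine suffice in general by
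Morgan, Rapinchuk, and Sury \cite{mrs}; see \cite{jz} for an improvement
and \cite{kpv} for an announced bound of seven. So the main interest of our
theorem lies in the rings with finitely many units, where no bounded number
of elementary factors is enough. These include $\F_q[T]$, for which
Nguyen \cite{nguyen17} used $52$ parameters when $q$ is odd. He has
recently found a single polynomial matrix that serves for all rings of
$S$-integers in function fields, without counting its variables
\cite{nguyen26}. Some uniform bound in Problem~\ref{problem}(a) might
similarly be extracted from the arguments of \cite{ln} and \cite{mrs}, but
we have not found one in the literature.

Like \cite{vaserstein} and \cite{ln}, we rely on an idea of Carter and
Keller \cite{ck}: a second-order linear recurrence can raise one entry of a
row to an arbitrary power modulo the other entry. Those papers then convert
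the result into a product of many polynomial matrices. We instead use the
value $n$ of the Pell form $x^2+txy+y^2$ as the base of the power. This
puts the whole recurrence inside the middle factor of \eqref{formula},
which we study in Section~\ref{sec:matrix}. What is left resembles the
primitive root problem in \cite{cw}, with the difference that the base may
vary. We solve it by taking the modulus to be a high power of one prime and
choosing the base afterwards.

Section~\ref{sec:Z} does this over $\Z$. Section~\ref{sec:number} treats
number fields, where Dirichlet's theorem and the reciprocity law are used in
the manner of Bass, Milnor, and Serre \cite{bms}; the proofs of two standard
lemmas are deferred to an appendix. Section~\ref{sec:function} treats
function fields.

\section{A Polynomial Matrix and Its Pell Conics}\label{sec:matrix}

Until Section~\ref{sec:statement}, $\OO$ is any commutative ring. A pair
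$(\alpha,\beta)\in\OO^2$ is {\em primitive} if $\alpha\OO+\beta\OO=\OO$.
Set
\[
L(u):=\begin{bmatrix}1&0\\u&1\end{bmatrix}
\quad\text{and}\quad
U(u):=\begin{bmatrix}1&u\\0&1\end{bmatrix}.
\]

\begin{definition}\label{def:M}
In $\Z[x,y,t]$ put $n:=x^2+txy+y^2$ and $s:=t-n$. Define
\begin{align*}
M(x,y,t)&:=\begin{bmatrix}x+yn&1-ns\\-1-y^2s&s(x+ys)\end{bmatrix},\\
\Phi(u_1,u_2,u_3;x,y,t)&:=L(u_1)\,M(x,y,t)\,L(u_2)\,U(u_3),\\
\Psi(u_1,u_2,u_3,u_4;x,y,t)&:=\Phi(u_1,u_2,u_3;x,y,t)\,L(u_4).
\end{align*}
\end{definition}

\begin{proposition}\label{det}
The matrices $M$, $\Phi$, and $\Psi$ have determinant $1$.
\end{proposition}

\begin{proof}
Write $b=1-ns$. Since $n+s=t$, we have
\[
(x+yn)(x+ys)=x^2+txy+y^2ns=n-y^2b .
\]
Therefore $\det M=s(n-y^2b)+b(1+y^2s)=ns+b=1$.
\end{proof}

\subsection{Moving Along a Pell Conic}

The upper right entry of $M$ depends only on $t$ and $n$, so for fixed $t$
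it is constant on each conic $x^2+txy+y^2=n$. The conic has the
automorphism
\begin{equation}\label{step}
(x,y)\longmapsto(-y,\;x+ty),
\end{equation}
which is the recurrence for the convergents of the periodic continued
fraction $t-1/(t-1/(t-\cdots))$. When $n=k^2$ the conic also has the
point $(k,0)$. The next definition describes the rows obtained from the
orbit of this point.

\begin{definition}
A pair $(\alpha,b)\in\OO^2$ is a {\em Pell pair} if there are $k\in\OO$
and an odd integer $j\ge1$ such that
\[
b\equiv1\pmod{k^2}\qquad\text{and}\qquad\alpha\equiv k^j\pmod b .
\]
\end{definition}

\begin{proposition}\label{reduce}
Let $g\in\SL_2(\OO)$ have first row $(\alpha,\beta)$. Suppose that
$(\alpha,b)$ is a Pell pair for some $b\equiv\beta\pmod\alpha$. Then
$g\in\Phi(\OO^6)$.
\end{proposition}

\begin{proof}
Write $j=2m+1$ and $b=1-k^2s$ with $s\in\OO$. Put $n=k^2$ and $t=n+s$, so
that $b=n^2-tn+1$. Let $(x_0,y_0)=(k,0)$, and obtain $(x_{i+1},y_{i+1})$
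from $(x_i,y_i)$ by \eqref{step}. Then $x_i^2+tx_iy_i+y_i^2=n$ for all
$i$, and
\[
x_{i+1}+y_{i+1}n=-y_i+(x_i+ty_i)n=n(x_i+y_in)-y_ib .
\]
By induction $x_m+y_mn\equiv kn^m=k^j\equiv\alpha\pmod b$.

Choose $u_2,u_3\in\OO$ with $\alpha=x_m+y_mn+u_2b$ and
$\beta=b+u_3\alpha$. The first row of $M(x_m,y_m,t)$ is $(x_m+y_mn,b)$, so
the first row of $g':=M(x_m,y_m,t)L(u_2)U(u_3)$ is $(\alpha,\beta)$. Hence
$g(g')^{-1}$ has first row $(1,0)$ and determinant $1$. It is therefore
$L(u_1)$ for some $u_1\in\OO$.
\end{proof}

\begin{example}
Take $(\alpha,\beta)=(18,11)$ and $b=29$. We have $29\equiv1\pmod{2^2}$
and $18\equiv2^{11}\pmod{29}$. Here $n=4$, $s=-7$, and $t=-3$. Five steps
along the conic $x^2-3xy+y^2=4$ lead from $(2,0)$ to $(42,110)$, and we
find
\[
M(42,110,-3)=\begin{bmatrix}482&29\\84699&5096\end{bmatrix},\qquad
\Phi(-175,-16,-1;42,110,-3)=\begin{bmatrix}18&11\\13&8\end{bmatrix}.
\]
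\end{example}

\begin{remark}\label{trivial}
Let $(\alpha,\beta)$ be primitive, with $\alpha$ equal to $0$ or to a unit.
Then there is a unit $b\equiv\beta\pmod\alpha$, namely $b=\beta$ or $b=1$
respectively, and $(\alpha,b)$ is a Pell pair with $k=1$. So in looking for
Pell pairs we may always assume that $\alpha$ is a nonzero nonunit.
\end{remark}

\subsection{The Parametrization}\label{sec:statement}

From now on $K$ is a global field, $S$ is a nonempty finite set of places
of $K$ containing all the archimedean ones, and $\OO$ is the ring of
$S$-integers. We call $\OO$ {\em totally imaginary} if every place in $S$
is complex, that is, if $\OO$ is the ring of integers of a totally
imaginary number field.

\begin{theorem}\label{main}
Let $\OO$ be a ring of $S$-integers in a global field.
\begin{enumerate}[\upshape(a)]
\item If $\OO$ is not totally imaginary, then $\Phi(\OO^6)=\SL_2(\OO)$.
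In particular $\Phi(\Z^6)=\SL_2(\Z)$.
\item In all cases $\Psi(\OO^7)=\SL_2(\OO)$.
\end{enumerate}
\end{theorem}

\begin{proof}
The values of $\Phi$ and $\Psi$ lie in $\SL_2(\OO)$ by
Proposition~\ref{det}. Part (a) follows from Proposition~\ref{reduce}
together with Theorem~\ref{thm:Z} below for $\Z$,
Theorem~\ref{thm:number} for number fields, and
Theorem~\ref{thm:function} for function fields.

For (b), we may by (a) assume that $\OO$ is totally imaginary. Let $w$ be
the number of roots of unity in $K$, and let $g\in\SL_2(\OO)$ have first
row $(\alpha,\beta)$. Choose $u_4\in\OO$ so that for each prime
$\fp\mid w$ we have $u_4\equiv0\pmod\fp$ if $\fp\nmid\alpha$, and
$u_4\equiv1\pmod\fp$ if $\fp\mid\alpha$. Then the upper left entry
$\alpha-u_4\beta$ of $gL(-u_4)$ is prime to $w$. By
Theorem~\ref{thm:number} and Proposition~\ref{reduce} we get
$gL(-u_4)\in\Phi(\OO^6)$.
\end{proof}

\begin{corollary}
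We have $4\le\nu(\OO)\le7$ for the ring of integers $\OO$ of every number
field, and $\nu(\OO)\le6$ if the field has a real place.
\end{corollary}

\begin{proof}
The lower bound is Zannier's \cite{zannier96}; see also
\cite[Remark~10]{ln}.
\end{proof}

\begin{corollary}
The pairs of coprime integers form a polynomial family with five parameters.
\end{corollary}

\begin{proof}
The first row of $\Phi$ does not involve $u_1$.
\end{proof}

\section{Pell Pairs over \texorpdfstring{$\Z$}{Z}}\label{sec:Z}

The following lemma lets a single congruence on $k$ take care of all powers
of $p$ at once.

\begin{lemma}\label{padic}
Let $p$ be an odd prime and let $\alpha\in\Z_p^\times$ not be a root of
unity. Put $r=\ord_p(\alpha^{p-1}-1)$, and let $k\in\Z_p$ satisfy
$k\equiv\alpha\pmod{p^{r+1}}$. Then for every $e\ge1$ there is an odd
integer $j\ge1$ with $\alpha\equiv k^j\pmod{p^e}$.
\end{lemma}

\begin{proof}
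We have $1\le r<\infty$ and $\ord_p(k^{p-1}-1)=r$. As $p$ is odd, the
nonnegative powers of $k^{p-1}$ are dense in $1+p^r\Z_p$. This group
contains $\alpha/k$. Hence $\alpha\equiv k^{1+(p-1)i}\pmod{p^e}$ for some
$i\ge0$, and $1+(p-1)i$ is odd.
\end{proof}

\begin{theorem}\label{thm:Z}
For all coprime integers $\alpha,\beta$ there is an integer
$b\equiv\beta\pmod\alpha$ such that $(\alpha,b)$ is a Pell pair.
\end{theorem}

\begin{proof}
By Remark~\ref{trivial} assume $|\alpha|\ge2$. Adding $\alpha$ to $\beta$
if necessary, assume also that $\beta$ is odd. One of $\pm\beta$ is then
congruent to $3$ modulo $4$. By Dirichlet's theorem there is a prime
$p>|\alpha|$ with $p\equiv3\pmod4$ such that one of $\pm p$, which we call
$\pi$, satisfies $\pi\equiv\beta\pmod\alpha$. Let $r$ be as in
Lemma~\ref{padic}, and put $\lambda=2\varphi(|\alpha|)$, where $\varphi$
is Euler's function. Note that $p\nmid2\lambda\alpha$.

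For either sign $\varepsilon=\pm1$, Dirichlet's theorem gives a prime $q$
with
\[
q\equiv\varepsilon\alpha\pmod{p^{r+1}}\qquad\text{and}\qquad
q\equiv-1\pmod{2\lambda}.
\]
Since $q\equiv3\pmod4$, quadratic reciprocity gives
\[
\left(\frac{\pi}{q}\right)
=\operatorname{sgn}(\pi)\left(\frac{-q}{p}\right)
=\operatorname{sgn}(\pi)\left(\frac{-\varepsilon\alpha}{p}\right).
\]
Because $p\equiv3\pmod4$, the right side changes sign with $\varepsilon$.
Fix $\varepsilon$ and $q$ so that it equals $1$, and set
\[
k=\varepsilon q,\qquad e=q(q-1)/2,\qquad b=\pi^e .
\]
Then $\pi^{(q-1)/2}\equiv1\pmod q$, so $b\equiv1\pmod{k^2}$. Both $q$ and
$(q-1)/2$ are congruent to $-1$ modulo $\lambda$, so $e\equiv1\pmod\lambda$
and $b\equiv\pi\equiv\beta\pmod\alpha$. Finally
$k\equiv\alpha\pmod{p^{r+1}}$, so Lemma~\ref{padic} gives an odd $j$ with
$\alpha\equiv k^j\pmod b$.
\end{proof}

This completes the proof that \eqref{formula} parametrizes $\SL_2(\Z)$.

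\section{Pell Pairs over \texorpdfstring{$S$}{S}-Integers in Number Fields}
\label{sec:number}

We first recall a piece of class field theory that is valid for all global
fields. For a nonzero ideal $\fm$ of $\OO$, the {\em ray class field of
$\OO$ modulo $\fm$} is a finite abelian extension of $K$, unramified outside
$\fm$, in which every place of $S$ splits completely. Two ideals of $\OO$
prime to $\fm$ have the same Artin symbol in it if and only if their
quotient is generated by an element $\gamma\in K^\times$ with
$\ord_\fp(\gamma-1)\ge\ord_\fp(\fm)$ for all $\fp\mid\fm$. In particular,
let $c\in\OO$ be nonzero and prime to $\fm$. Then any prime ideal not
dividing $\fm$ that has the same Artin symbol as $c\OO$ has a generator
congruent to $c$ modulo $\fm$.

For the rest of this section $K$ is a number field, $\mu$ is its group of
roots of unity, and $w=\#\mu$. Let $T$ be the union of $S$ with the set of
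places dividing $w$. For a place $v$ let $(\ ,\ )_v$ be the Hilbert symbol
of order $w$. It is a nondegenerate bimultiplicative pairing on
$K_v^\times/K_v^{\times w}$ with values in $\mu$, and
$\prod_v(x,y)_v=1$ for $x,y\in K^\times$. Suppose that $v\notin T$ and that
$x$ is a unit at $v$. Then $(x,y)_v=1$ for every unit $y$; and for a
uniformizer $y$ we have $(x,y)_v=1$ if and only if $v$ splits completely in
$K(x^{1/w})$. See \cite[V.3 and VI.8]{neukirch}.

The next two lemmas are versions of results in the appendix of \cite{bms}.
We prove them in Appendix~\ref{app}.

\begin{lemma}\label{dirichlet}
Let $\fm$ be a nonzero ideal of $\OO$, let $a\in\OO$ be prime to $\fm$, and
let $x_v\in K_v^\times$ for $v\in S$. The prime ideals of $\OO$ having a
generator $c$ with
\[
c\equiv a\pmod\fm\qquad\text{and}\qquad
c\in x_vK_v^{\times w}\quad\text{for all }v\in S
\]
contain a set of positive Dirichlet density.
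\end{lemma}

At a place $v\notin S$, the condition $c\in x_vK_v^{\times w}$ for a unit
$x_v$ is implied by a congruence modulo a high power of $v$. So
Lemma~\ref{dirichlet} also allows finitely many such conditions at places
not dividing $\fm$.

\begin{lemma}\label{symbols}
Let $\alpha\in\OO$. Suppose that $\OO$ is not totally imaginary, or that
$\alpha$ is prime to $w$. Then there are a subset $T_0\subseteq T$ and
elements $x_v,y_v\in K_v^\times$ for $v\in T_0$ such that
\begin{enumerate}[\upshape(a)]
\item $\prod_{v\in T_0}(x_v,y_v)_v$ generates $\mu$;
\item if $v\in T_0\setminus S$, then $\alpha$, $x_v$, and $y_v$ are units
at $v$.
\end{enumerate}
\end{lemma}

Over $\Z$ we arranged that $(q-1)/2$ be prime to $\lambda$. The analogous
condition cannot always be met by a principal prime ideal: in
$\Z[\sqrt{-5}]$ every principal ideal of odd norm has norm congruent to $1$
modulo $4$. The following lemma takes its place.

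\begin{lemma}\label{order}
Let $\lambda$ be a positive multiple of $w$ and let $h\ge1$. Let $\pi\OO$
and $\kappa\OO$ be distinct nonzero prime ideals, neither dividing
$\lambda$, and suppose that $\kappa\OO$ splits completely in
$K(\pi^{1/w})$. Then there is $k\in\OO$ with $k\equiv\kappa\pmod{\pi^h}$
such that the order of $\pi$ in $(\OO/k^2\OO)^\times$ is prime to
$\lambda$.
\end{lemma}

\begin{proof}
Let $N=\#(\OO/\kappa\OO)$, and let $m$ be the largest divisor of $N-1$ all
of whose prime factors divide $\lambda$. Then $w\mid m$, the integer
$(N-1)/m$ is prime to $\lambda$, and $\pi\nmid m$. Write $\mu_d$ for the
group of $d$-th roots of unity. Let $H$ be the compositum of
$K(\mu_{m\lambda})$, $K(\pi^{1/w})$, and the ray class field of $\OO$
modulo $\pi^h$. It is abelian over $K$ and unramified at $\kappa\OO$. The
Frobenius element $\sigma\in\Gal(H/K)$ of $\kappa\OO$ fixes
$K':=K(\mu_m)$ and every $w$-th root of $\pi$.

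Let $\rho^m=\pi$. We claim that $\sigma$ is trivial on $H\cap K'(\rho)$.
The prime $\pi\OO$ is unramified in $K'$, so $X^m-\pi$ is irreducible over
$K'$ by Eisenstein's criterion. By Kummer theory
$H\cap K'(\rho)=K'(\rho^{m/d})$ for some $d\mid m$. The field
$K(\rho^{m/d})$ lies in $H$, so it is Galois over $K$. As $X^d-\pi$ is
irreducible over $K$, this field contains $\mu_d$. But it is totally
ramified at $\pi\OO$, while $K(\mu_d)$ is unramified there. Thus
$\mu_d\subset K$ and $d\mid w$. So $\rho^{m/d}$ is a power of the $w$-th
root $\rho^{m/w}$ of $\pi$, which proves the claim.

Hence $\sigma$ extends to $\tau\in\Gal(H(\rho)/K)$ with $\tau(\rho)=\rho$.
By Chebotarev's theorem there is a prime $\fq\nmid\lambda\pi$ of $\OO$,
unramified in $H(\rho)$, and a prime $\fQ$ above it with Frobenius element
$\tau$. Restricting $\tau$ to the ray class field, we see that $\fq=k\OO$
with $k\equiv\kappa\pmod{\pi^h}$. Restricting it to $K(\mu_{m\lambda})$,
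we see that $\N\fq\equiv N\pmod{m\lambda}$. Thus $\N\fq-1=mm'$ with $m'$
prime to $\lambda$. Since $\tau$ fixes $\rho$,
\[
\pi^{m'}=\rho^{\N\fq-1}\equiv1\pmod{\fQ}.
\]
So $\pi^{m'}\equiv1\pmod\fq$. The group $(1+\fq)/(1+\fq^2)$ has order
$\N\fq$. Therefore the order of $\pi$ modulo $k^2$ divides $m'\N\fq$, which
is prime to $\lambda$.
\end{proof}

\begin{theorem}\label{thm:number}
Let $\OO$ be a ring of $S$-integers in a number field and let
$(\alpha,\beta)\in\OO^2$ be primitive. Suppose that $\OO$ is not totally
imaginary, or that $\alpha$ is prime to $w$. Then there is
$b\equiv\beta\pmod\alpha$ such that $(\alpha,b)$ is a Pell pair.
\end{theorem}

\begin{proof}
By Remark~\ref{trivial} assume that $\alpha$ is a nonzero nonunit. In
particular it is not a root of unity. Put
$\lambda=w\cdot\#(\OO/\alpha\OO)^\times$, and take $T_0$, $x_v$, $y_v$ from
Lemma~\ref{symbols}.

By Lemma~\ref{dirichlet} and Lemma~\ref{symbols}(b) there is a prime
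element $\pi\in\OO$ with
\[
\pi\equiv\beta\pmod\alpha\qquad\text{and}\qquad
\pi\in x_vK_v^{\times w}\quad\text{for }v\in T_0 .
\]
The primes of residue degree greater than $1$ have density $0$. So we may
require that the completion of $K$ at $\pi$ be $\Q_p$ for a prime
$p\nmid\lambda$. Then $p$ is odd, the place $\pi$ is not in $T$, and
$\alpha\in\Z_p^\times$. Let $r$ be as in Lemma~\ref{padic}.

By Lemma~\ref{symbols}(a) there is an integer $i$ with
\begin{equation}\label{balance}
(\pi,\alpha)_\pi\prod_{v\in T_0}(x_v,y_v)_v^{\,i}=1 .
\end{equation}
Apply Lemma~\ref{dirichlet} again to get a prime element
$\kappa\nmid\lambda\pi$ with
\[
\kappa\equiv\alpha\pmod{\pi^{r+1}},\qquad
\kappa\in y_v^iK_v^{\times w}\ \ (v\in T_0),\qquad
\kappa\in K_v^{\times w}\ \ (v\in T\setminus T_0).
\]
As $p\nmid w$, the quotient $\kappa/\alpha$ is a $w$-th power in $\Q_p$,
so $(\pi,\kappa)_\pi=(\pi,\alpha)_\pi$. By \eqref{balance} the product of
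$(\pi,\kappa)_v$ over $v\in T\cup\{\pi\}$ is $1$. At each remaining place
other than $\kappa$, both $\pi$ and $\kappa$ are units. The product formula
now gives $(\pi,\kappa)_\kappa=1$. That is, $\kappa\OO$ splits completely
in $K(\pi^{1/w})$.

Lemma~\ref{order} with $h=r+1$ yields $k\equiv\alpha\pmod{\pi^{r+1}}$ such
that the order of $\pi$ modulo $k^2$ is prime to $\lambda$. Let $e\ge1$ be
a multiple of this order with $e\equiv1\pmod\lambda$, and put $b=\pi^e$.
Then $b\equiv1\pmod{k^2}$ and $b\equiv\pi\equiv\beta\pmod\alpha$. Since
$\OO/b\OO=\Z_p/p^e\Z_p$, Lemma~\ref{padic} gives an odd $j$ with
$\alpha\equiv k^j\pmod b$.
\end{proof}

\begin{remark}
The seventh parameter in Theorem~\ref{main} serves only to make
Lemma~\ref{symbols} applicable. We do not know whether six parameters
suffice for every imaginary quadratic field.
\end{remark}

\section{Pell Pairs over \texorpdfstring{$S$}{S}-Integers in Function Fields}
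\label{sec:function}

In positive characteristic the powers of one element are never dense in an
open group of local units, so Lemma~\ref{padic} has no analogue. Here we
choose $k$ first and take $b$ to be prime. As in the function field case of
Artin's primitive root conjecture \cite{bilharz}, the tool is the Riemann
hypothesis for curves.

We use Chebotarev's theorem in the following form
\cite[Proposition~6.4.8]{fj}. Let $K$ have constant field $\F_q$, let $E/K$
be a finite Galois extension with constant field $\F_{q^\delta}$, and let
$\tau\in\Gal(E/K)$ act trivially on $\F_{q^\delta}$. Then there is $c>0$
such that, for all large $r$, at least $cq^{\delta r}/r$ places of $K$ of
degree $\delta r$ have $\tau$ in their Frobenius class.

\begin{theorem}\label{thm:function}
Let $\OO$ be a ring of $S$-integers in a global function field and let
$(\alpha,\beta)\in\OO^2$ be primitive. Then there is
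$b\equiv\beta\pmod\alpha$ such that $(\alpha,b)$ is a Pell pair.
\end{theorem}

\begin{proof}
Again assume that $\alpha$ is a nonzero nonunit. Let $\F_q$ be the constant
field of $K$. Fix $v\in S$ and put
\[
\delta=\deg v,\qquad Q=q^\delta,\qquad m=Q-1,\qquad K'=K\F_Q .
\]
By the Riemann--Roch theorem, for every large $N$ there is an element of
$\alpha\OO$ with a pole of order exactly $N$ at $v$. So we can choose
$k\in1+\alpha\OO$ with $\ord_v(k)=-N<0$ and
$\ord_v(\alpha/k)\equiv1\pmod m$. Choose $\beta_0\in\OO$ with
$\beta_0\equiv\beta\pmod\alpha$ and $\beta_0\equiv1\pmod{k^2}$. Let $H$ be
the ray class field of $\OO$ modulo $\alpha k^2$, and let
$\sigma\in\Gal(H/K)$ be the Artin symbol of $\beta_0\OO$.

The field $H\cap K'$ is a constant field extension of $K$, say of degree
$d$. Every place of $S$ splits completely in it, and so has degree
divisible by $d$. A principal divisor has degree $0$, so the degree of the
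ideal $\beta_0\OO$ is also divisible by $d$. Hence $\sigma$ is trivial on
$H\cap K'$, and it extends to an automorphism of $HK'$ fixing $K'$.

Let $\rho^m=\alpha/k$ and $E=HK'(\rho)$. This is a Galois extension of $K$.
The place $v$ splits completely in $HK'$, and
$\ord_v(\alpha/k)\equiv1\pmod m$. So $E/HK'$ has degree $m$ and is totally
ramified above $v$. It follows that $E$ has constant field $\F_Q$, and that
$\sigma$ extends to $\tau\in\Gal(E/K')$ with $\tau(\rho)=\rho$.

Let $r$ be a large prime; below, the implied constants do not depend on
$r$ or $\ell$. At least $cQ^r/r$ places $\fp$ of degree $\delta r$ have
$\tau$ in their Frobenius class, and for large $r$ none of them lies in $S$
or divides $\alpha k$. Each such $\fp$ has the following two properties:
\begin{equation}\label{good}
\fp=b\OO\ \text{ with }\ b\equiv\beta_0\!\!\pmod{\alpha k^2},
\qquad \alpha/k\text{ is an $m$-th power modulo }\fp .
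\end{equation}

Put $m'=(Q^r-1)/m$. Then $m'\equiv r\pmod m$, so $m'$ is prime to $m$. If
$\ell$ is a prime factor of $m'$, then $Q$ has order $r$ modulo $\ell$,
whence $\ell>r$. So $m'$ is odd and has $O(r/\log r)$ prime factors. Fix
one of them, $\ell$. Since $\ell>r>N$, the smooth projective curve $C_\ell$
with function field $K(k^{1/\ell})$ is geometrically irreducible. It is a
tame cover of the curve of $K$, branched only at zeros and poles of $k$, so
its genus is $O(\ell)$. By Weil's theorem
\[
\#C_\ell(\F_{Q^r})\le Q^r+O(\ell Q^{r/2}).
\]
A place of degree $\delta r$ at which $k$ reduces to a nonzero $\ell$-th
power accounts for $\delta r\ell$ of these points. Thus there are at most
$Q^r/r^2+O(Q^{r/2}/r)$ such places. Summing over $\ell$ gives
$O(Q^r/(r\log r))$ places in all, which is less than $cQ^r/r$ for large $r$.

Consequently there is a place $\fp$ of degree $\delta r$ that satisfies
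\eqref{good} and modulo which $k$ is not an $\ell$-th power for any prime
$\ell\mid m'$. The group $(\OO/\fp)^\times$ is cyclic of order $mm'$, and
$m'$ is prime to $2m$. So $k^{2m}$ generates its subgroup of $m$-th powers.
By \eqref{good} we get $\alpha\equiv k^{1+2mi}\pmod b$ for some $i\ge0$.
Also $b\equiv1\pmod{k^2}$ and $b\equiv\beta\pmod\alpha$, as required.
\end{proof}

\appendix

\section{Proofs of the Auxiliary Lemmas}\label{app}

We keep the notation of Section~\ref{sec:number}.

\begin{proof}[Proof of Lemma~\ref{dirichlet}]
For $v\notin S$ let $W_v$ be the group of units of $K_v$ congruent to $1$
modulo $\fm$; this is the full unit group if $v\nmid\fm$. For $v\in S$ let
$W_v=K_v^{\times w}$. Then $W=\prod_vW_v$ is an open subgroup of the
id\`ele group of $K$, so $K^\times W$ has finite index. Let $\iota$ be the
id\`ele with component $x_v$ at $v\in S$, component $a$ at $v\mid\fm$, and
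component $1$ elsewhere. For a prime $\fp\nmid\fm$ of $\OO$, let
$\varpi_\fp$ be an id\`ele that is a uniformizer at $\fp$ and $1$ elsewhere.
By class field theory and Chebotarev's theorem, the primes $\fp$ with
$\varpi_\fp\in\iota^{-1}K^\times W$ have positive density. For such a
prime there is $c\in K^\times$ with $c\in\iota\varpi_\fp W$. This $c$
generates $\fp$ and satisfies the stated conditions.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{symbols}]
Suppose first that $S$ contains a place $v$ that is not complex, and take
$T_0=\{v\}$. If $v$ is real, then $w=2$ and we take $x_v=y_v=-1$. If $v$ is
finite, let $x_v$ be a uniformizer. It has order $w$ in
$K_v^\times/K_v^{\times w}$, so by nondegeneracy $y\mapsto(x_v,y)_v$ maps
onto $\mu$.

Now suppose that $\OO$ is totally imaginary, so that $\alpha$ is prime to
$w$. Let $T_0$ consist of one place $v$ above each prime $\ell\mid w$. The
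pairing $(\ ,\ )_v^{w/\ell}$ is the Hilbert symbol of order $\ell$. It is
nondegenerate on $K_v^\times/K_v^{\times\ell}$, which has dimension
$D=[K_v:\Q_\ell]+2\ge3$ over $\F_\ell$. The units span a subspace of
dimension $D-1>D/2$, and the pairing cannot vanish identically on it. So
there are units $x_v,y_v$ with $(x_v,y_v)_v^{w/\ell}\ne1$. After replacing
$y_v$ by a power, $(x_v,y_v)_v$ generates the Sylow $\ell$-subgroup of
$\mu$. The product over $v\in T_0$ then generates $\mu$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bms}
H.~Bass, J.~Milnor, and J.-P.~Serre,
\emph{Solution of the congruence subgroup problem for $\SL_n$ $(n\ge3)$ and
$\mathrm{Sp}_{2n}$ $(n\ge2)$},
Publ. Math. IH\'ES \textbf{33} (1967), 59--137.

\bibitem{bilharz}
H.~Bilharz,
\emph{Primdivisoren mit vorgegebener Primitivwurzel},
Math. Ann. \textbf{114} (1937), 476--492.

\bibitem{ck}
D.~Carter and G.~Keller,
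\emph{Bounded elementary generation of $\SL_n(\OO)$},
Amer. J. Math. \textbf{105} (1983), 673--687.

\bibitem{cw}
G.~Cooke and P.~J.~Weinberger,
\emph{On the construction of division chains in algebraic number rings, with
applications to $\SL_2$},
Comm. Algebra \textbf{3} (1975), 481--524.

\bibitem{fj}
M.~D.~Fried and M.~Jarden,
\emph{Field Arithmetic}, 3rd ed., Springer, 2008.

\bibitem{jz}
B.~W.~Jordan and Y.~Zaytman,
\emph{On the bounded generation of arithmetic $\SL_2$},
Proc. Natl. Acad. Sci. USA \textbf{116} (2019), 18880--18882.

\bibitem{kpv}
B.~Kunyavski\u{\i}, E.~Plotkin, and N.~Vavilov,
\emph{Uniform bounded elementary generation of Chevalley groups},
preprint (2023).

\bibitem{ln}
M.~Larsen and D.~Q.~N.~Nguyen,
\emph{Polynomial parametrization for $\SL_2$ over quadratic number rings},
Int. Math. Res. Not. (2021), no.~9, 6993--7003.
Numbering as in arXiv:1808.05349.

\bibitem{mrs}
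A.~V.~Morgan, A.~S.~Rapinchuk, and B.~Sury,
\emph{Bounded generation of $\SL_2$ over rings of $S$-integers with
infinitely many units},
Algebra Number Theory \textbf{12} (2018), 1949--1974.

\bibitem{neukirch}
J.~Neukirch,
\emph{Algebraic Number Theory}, Springer, 1999.

\bibitem{nguyen17}
D.~Q.~N.~Nguyen,
\emph{Certain sets over function fields are polynomial families},
Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{17} (2017), 205--230.

\bibitem{nguyen26}
D.~Q.~N.~Nguyen,
\emph{Polynomial parametrization of $\SL_2$ over global function field
rings}, arXiv:2610.12705 (2026).

\bibitem{skolem}
Th.~Skolem,
\emph{Diophantische Gleichungen}, Springer, Berlin, 1938.

\bibitem{vaserstein}
L.~Vaserstein,
\emph{Polynomial parametrization for the solutions of Diophantine equations
and arithmetic groups},
Ann. of Math. (2) \textbf{171} (2010), 979--1009.

\bibitem{vsemirnov}
M.~Vsemirnov,
\emph{Short unitriangular factorizations of $\SL_2(\Z[1/p])$},
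Q. J. Math. \textbf{65} (2014), 279--290.

\bibitem{zannier96}
U.~Zannier,
\emph{Remarks on a question of Skolem about the integer solutions of
$x_1x_2-x_3x_4=1$},
Acta Arith. \textbf{78} (1996), 153--164.

\bibitem{zannier03}
U.~Zannier,
\emph{Parametrizing $\SL_2(\Z)$ and a question of Skolem},
Acta Arith. \textbf{110} (2003), 331--337.

\end{thebibliography}

\end{document}
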